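# Counterexamples to the division problem for semilinear wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The division problem asks whether a semilinear wave equation can be solved for data that are small in the scale invariant $\ell^1$ Besov space. We show that the answer is negative in two borderline cases. In $5+1$ dimensions, the one dimension left undecided for general quadratic derivative nonlinearities, arbitrarily small smooth data for $\Box\phi=|\partial\phi|^2$ blow up in arbitrarily short time. In $3+1$ dimensions, the same happens for a system satisfying the null condition, and uniform well-posedness fails for every null form system that contains an antisymmetric null form. The proofs use thin traveling waves to amplify signals moving along nearby null rays, a mechanism found by Anderson and Zbarsky.

## 1. Introduction

This paper concerns the Cauchy problem in $\mathbb R^{n+1}$ for
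$$\Box\phi=\mathcal N(d\phi,d\phi),\qquad \mathcal N(d\phi,d\psi)_i=\sum_{j,k}q_{ijk}(d\phi_j,d\psi_k).\tag{1}$$
Here $\phi$ takes values in $\mathbb R^m$, the $q_{ijk}$ are bilinear forms with constant coefficients, and $\mathcal N$ is symmetric. The *null condition* holds if $q_{ijk}(\xi,\xi)=0$ for all null covectors $\xi$. Each $q_{ijk}$ is then the sum of an antisymmetric form and a multiple of
$$Q_0(f,g)=\partial_tf\,\partial_tg-\nabla f\cdot\nabla g.$$

Spacetime dilations preserve both (1) and the norm of $\dot B^{n/2}_{2,1}\times\dot B^{n/2-1}_{2,1}$. This is the natural space for a perturbative theory at the critical regularity, because its dyadic frequency pieces can be added without loss. What remains is to invert $\Box$ near the light cone without losing a logarithm, which is called the *division problem*. Tataru solved it for wave maps with $n\ge2$ in [18, 20], by a fixed point argument based on the structure of $Q_0$. Candy and Herr gave another proof in [3]. For $n=1$, Tao showed in [16] that wave maps are ill-posed in this space.

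For general $\mathcal N$, Sterbenz solved the division problem when $n\ge6$ in [14]. In low dimensions, Lindblad's counterexamples [8, 9] obstruct local existence, and Liu and Wang [10] proved ill-posedness in $H^{(n+5)/4}$ for $n\le5$. That space is contained in $B^{n/2}_{2,1}$ when $n\le4$, but not when $n=5$. Since Tataru [19] proved local well-posedness in $H^s(\mathbb R^5)$ for all $s>5/2$, the critical Besov space in $5+1$ dimensions lies between the known positive and negative results.

Under the null condition, the corresponding dimension is $n=3$. Klainerman and Machedon proved local well-posedness in $H^2$ in [5], and then in $H^s$ for every $s>3/2$ in [6, 7]. Zhou [22] showed that the iteration breaks down above the scaling exponent when $n=2$. Some low dimensional global results assume angular regularity instead; see [15], and [21] for recent work on quasilinear equations. To our knowledge, neither of the two borderline division problems had been decided.

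We treat them through two examples. The first is the scalar equation
$$\Box\phi=|\partial\phi|^2=(\partial_t\phi)^2+|\nabla\phi|^2\quad\text{in }\mathbb R^{5+1}.\tag{2}$$
The second is a system in $\mathbb R^{3+1}$ satisfying the null condition. With spatial coordinates $(x,y_1,y_2)$ and $Q(f,g)=\partial_xf\,\partial_{y_1}g-\partial_{y_1}f\,\partial_xg$, it reads
$$\Box\phi_1=0,\qquad \Box\phi_2=Q(\phi_1,\phi_2),\qquad \Box\phi_3=Q(\phi_2,\phi_3)+Q_0(\phi_3,\phi_3).\tag{3}$$

**Theorem 1 (Rough Version of Main Results).** *Both (2) and (3) have smooth data, arbitrarily small in the critical $\ell^1$ Besov space, that blow up in arbitrarily short time. In $3+1$ dimensions, no system satisfying the null condition is uniformly well-posed in this space unless $Q_0$ is its only null form.*

The idea comes from the work of Anderson and Zbarsky [2] on the stability of large plane waves. A signal following a null ray through a background wave is multiplied by $e^h$, where $h$ is the integral along the ray of a derivative of the background. They observed that a ray at angle $T^{-1/2}$ remains in a plane wave of unit thickness for time $T$, so that an antisymmetric null form produces growth like $e^{c\sqrt T}$. They also used the fact that only a disc of radius $\sqrt T$ in the wave front takes part in the interaction. This localization appears in Lindblad's examples as well.

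Here is how these observations bear on our problem, at a heuristic level. A wave of amplitude $A$ contributes about $A\sqrt T$ to $h$ through an antisymmetric null form, and about $AT$ through a term violating the null condition. After localization to the disc, its $L^2$ norm is $AT^{(n-1)/4}$. The contribution and the norm are comparable for all $T$ exactly when $n=3$ in the first case and $n=5$ in the second. Now superpose $N$ waves of norm $\epsilon$, with equal thickness and different values of $T$. They are almost orthogonal and lie in a *single* dyadic frequency block. Their Besov norm is therefore $\epsilon\sqrt N$, whereas $h\approx\epsilon N$.

Turning this gain into a singularity takes further work. For (2), the background is itself nonlinear, and we bound $h$ from below using a positive average of the fundamental solution. We then put the factor $e^{-h}$ into a test function argument of the type in [12]. For (3), a single amplification is too weak for our purposes, so we use two. The wave $\phi_1$ amplifies a plane wave in $\phi_2$, which acts on $\phi_3$ along the grazing ray of [2]. Nirenberg's transformation, also used in [2], then gives blow up.

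Sections 2 and 3 contain the notation and the precise statements. Section 4 gives the geometric estimates, and Section 5 treats (2). Sections 6 through 8 treat (3), and Section 9 treats general systems. Section 10 lists some remaining questions.

## 2. Notation and Coordinate Systems

We write $\mathbf x=(x,y)\in\mathbb R\times\mathbb R^{n-1}$ and $\phi[t]=(\phi,\partial_t\phi)(t)$. The symbols $\nabla$ and $\partial$ denote the spatial and spacetime gradients. We set
$$u=t-x,\quad v=t+x,\quad \partial_u=\tfrac12(\partial_t-\partial_x),\quad \partial_v=\tfrac12(\partial_t+\partial_x),$$
so that $\Box=\partial_t^2-\Delta=4\partial_u\partial_v-\Delta_y$. Given $0<\delta\le1$, let $U=u/\delta$ and $Y=y/\sqrt\delta$. The coordinate vector fields of the system $(t,U,Y)$ are
$$L=\partial_t+\partial_x,\qquad \partial_U=-\delta\partial_x,\qquad \nabla_Y=\sqrt\delta\,\nabla_y,$$
and
$$\Box_\delta:=\delta\Box=\delta L^2+2L\partial_U-\Delta_Y.$$
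We use the null segment and the boxes
$$\ell=\{(t,t,0):0\le t\le1\},\qquad S_\delta(r)=\{0\le t\le1,\ |U|\le r,\ |Y|\le r\}.$$
The part of the solid backward light cone of $p$ lying in $t\ge0$ is denoted by $J(p)$.

Fix a nonnegative $F\in C_c^\infty((0,3))$ with $F(U)=U$ on $[\frac14,2]$. Fix also a nonnegative $\zeta\in C_c^\infty(\{|Y|<5\})$ with $\zeta=1$ for $|Y|\le4$.

Let $P_k$ be the Fourier projection to $2^{k-1/2}\le|\xi|<2^{k+1/2}$ for $k\ge1$, and let $P_0$ project to the remaining frequencies. For $\beta\ge0$, define
$$\|f\|_{B^{s,\beta}}=\sum_{k\ge0}(1+k)^\beta2^{ks}\|P_kf\|_{L^2},\qquad X^\beta=B^{n/2,\beta}\times B^{n/2-1,\beta}.$$
Thus $X:=X^0$ is the critical Besov space, and $X^\beta$ is strictly smaller for $\beta>0$. For $n\ge3$, the $X$ norm dominates its homogeneous version. We write $\mathcal H^j=H^j\times H^{j-1}$.

The constants $C,c>0$ are independent of the parameters $\delta$, $N$ and $\Lambda$ used below. Finite speed of propagation is used throughout.

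## 3. Main Theorems

**Theorem 2.** *For every $\epsilon>0$ there is a nonnegative $g\in C_c^\infty(\mathbb R^5)$, supported in $|\mathbf x|<\epsilon$ and with $\|(0,g)\|_X<\epsilon$, such that (2) has no smooth solution on $[0,\epsilon]\times\mathbb R^5$ with data $(0,g)$.*

Under the null condition, we can even allow some logarithmic regularity beyond scaling.

**Theorem 3.** *Let $n=3$ and $0\le\beta<\frac12$. For every $\epsilon>0$, the system (3) has smooth data, supported in $|\mathbf x|<\epsilon$ and of $X^\beta$ norm less than $\epsilon$, for which $\sup\phi_3(t,\cdot)\to+\infty$ as $t\uparrow T_*$ for some $T_*<\epsilon$.*

**Corollary 4.** *There are compactly supported data for (3), arbitrarily small in $X^\beta$ and smooth away from the origin, with no bounded weak solution in $C([0,T];H^1)\cap C^1([0,T];L^2)$ for any $T>0$. In particular, there is no solution with $\phi[\cdot]\in C([0,T];X)$.*

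Now consider any system (1) in $\mathbb R^{3+1}$ satisfying the null condition. For $e\in\mathbb R^m$ and orthonormal $\omega,\nu\in\mathbb R^3$, define a matrix $B=B(e,\omega,\nu)$ by
$$Bw=\mathcal N\big(e\,\nu\cdot d\mathbf x,\ w\,(dt-\omega\cdot d\mathbf x)\big).$$

**Condition 1.** *Some $B(e,\omega,\nu)$ is nonzero.*

**Condition 2.** *Some $B(e,\omega,\nu)$ is not similar to a real antisymmetric matrix.*

The form $Q_0$ contributes nothing to $B$, while an antisymmetric form vanishing on all pairs $(\nu\cdot d\mathbf x,\,dt\pm\omega\cdot d\mathbf x)$ is zero. Hence Condition 1 holds exactly when an antisymmetric null form is present. Condition 2 holds, for example, if some $B$ has an eigenvalue with nonzero real part, which is the instability condition of [2].

**Theorem 5.** *Let $\epsilon,T>0$. Suppose that all $C_c^\infty$ data of $X$ norm less than $\epsilon$ have smooth solutions on $[0,T]\times\mathbb R^3$. Consider the solution map from these data, with the $X$ norm, to $C([0,T];B^{3/2}_{2,1})$.*

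1. *Under Condition 1, this map is not uniformly continuous.*
2. *Under Condition 2, this map is unbounded.*

Dilation by a fixed power of $2$ is bounded on $X^\beta$ and preserves the equations. It therefore suffices to work on the time interval $[0,1]$. In Theorems 2 and 3, it suffices to find data in a fixed ball whose norms tend to zero.

## 4. Geometry of the Interaction

The first lemma is a rescaled form of the estimate on the interaction region in [2].

**Lemma 6.** *If $p\in S_\delta(2)$, then $J(p)\cap\{u\ge0\}\subset S_\delta(4)$.*

*Proof.* On this set we have $0\le u\le u_p\le2\delta$ and $0\le v_p-v\le2$. Consequently $|y-y_p|^2\le(u_p-u)(v_p-v)\le4\delta$. ∎

The small volume of these boxes enters through the following bounds.

**Lemma 7.** *Let $n=3$ or $5$, and let $j$ range over the two integers $(n\pm1)/2$.*

1. *If $\mu\ge2$ and $\|(f,g)\|_{\mathcal H^j}\le A\mu^{j-n/2}$ for both $j$, then $\|(f,g)\|_{X^\beta}\le CA(\log\mu)^\beta$.*
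2. *At $t=0$,*
$$\big\|\big(G_0(U,Y),\delta^{-1}G_1(U,Y)\big)\big\|_{\mathcal H^j}\le C\delta^{(n+1)/4-j}\|(G_0,G_1)\|_{\mathcal H^j}.$$

*Proof.* In the first part, the $k$th term of the norm is at most $CA(1+k)^\beta\min(2^k/\mu,\mu/2^k)^{1/2}$. In the second, $d\mathbf x=\delta^{(n+1)/2}dU\,dY$, and each spatial derivative costs at most $\delta^{-1}$. ∎

## 5. Blow Up in $5+1$ Dimensions

In this section $n=5$. For $v_0\in\mathbb R$, define on $\{v<v_0\}$
$$s=v_0-v,\qquad\Theta=1-U-\frac{|Y|^2}{s},\qquad\Psi=s^{-2}\Theta_+^3.$$
Both $4\partial_u\partial_v\Psi$ and $\Delta_y\Psi$ equal $24\delta^{-1}(s^{-4}|Y|^2\Theta_+-s^{-3}\Theta_+^2)$. Thus $\Psi$ is a nonnegative $C^2$ solution of $\Box\Psi=0$. It is supported in the backward cone of the point $(u,v,y)=(\delta,v_0,0)$.

For a solution $\phi$ of (2), the amplification along $\ell$ is governed by
$$h(t)=2\int_0^t(\partial_u\phi)(t',t',0)\,dt'.\tag{4}$$
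We first make this quantity large.

**Lemma 8.** *Let $\delta\le\frac14$, $\kappa>0$ and*
$$g=\frac{\kappa F(U)\zeta(Y)}{\delta+|Y|^2}.$$
*Then $\|(0,g)\|_X\le C\kappa|\log\delta|^{1/2}$. If (2) has a smooth solution on $[0,1]\times\mathbb R^5$ with data $(0,g)$, then, after a translation in $x$ by at most $\delta$,*
$$\int_0^1e^{h}\,dt\ge\tfrac14\exp(c\kappa|\log\delta|).$$

*Proof.* For $j\le2$ we have $|\nabla^jg|\le C\kappa\delta^{-j}(\delta+|Y|^2)^{-1}$ on the support of $g$. Since $Y\in\mathbb R^4$, this gives $\|g\|_{H^j}\le C\kappa\delta^{3/2-j}|\log\delta|^{1/2}$. The norm bound follows from Lemma 7.

The solution vanishes for $u\le0$. Write it in the coordinates $(u,v,y)$. For $-\delta<v_0\le1$, set
$$M(v_0)=\int(1-U)_+^4\,\phi(\delta U,v_0,0)\,dU,$$
where the integral is over the part of the line with $t\ge0$. Apply Green's identity to $\phi$ and $\Psi$ on $\{t\ge0,\ v\le v_1\}$, with $v_1<v_0$. As $\Box\phi\ge0$ and $\phi=0$ at $t=0$,
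$$-2\int_{v=v_1}\phi\,\partial_u\Psi\,du\,dy=\int_{v=v_1}(\Psi\partial_u\phi-\phi\partial_u\Psi)\,du\,dy\ \ge\int_{t=0,\ v\le v_1}g\Psi\,d\mathbf x.$$
We have $-\partial_u\Psi=3\delta^{-1}s^{-2}\Theta_+^2$. As $s\to0$, the function $s^{-2}\Theta_+^2$ concentrates at $Y=0$, and its integral in $Y$ is $\frac{\pi^2}{12}(1-U)_+^4$. Letting $v_1\uparrow v_0$ gives
$$\tfrac{\pi^2}{2}\delta^2M(v_0)\ge\int_{t=0,\ v<v_0}g\Psi\,d\mathbf x\ge0.$$

Suppose that $\delta\le v_0\le1$. The set $\{t=0,\ \frac14\le U\le\frac12,\ |Y|^2\le v_0/4\}$ has measure $c\delta^3v_0^2$. On it, $g\ge c\kappa/v_0$ and $\Psi\ge cv_0^{-2}$. Hence $M(v_0)\ge c\kappa\delta/v_0$.

For $0\le U\le1$, let
$$h_U(v)=\int_{-\delta U}^v(\partial_u\phi)(\delta U,v',0)\,dv'.$$
This is the quantity (4) for the ray $u=\delta U$, $y=0$. Integrate by parts in $U$, using that $\phi$ vanishes at $t=0$ and at $u=0$. For $\frac12\le v\le1$ we obtain
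$$\int_0^1(1-U)^5h_U(v)\,dU=\frac5\delta\int_{-\delta}^vM(v')\,dv'\ge c\kappa|\log\delta|.$$
So for some $U$, the mean of $h_U$ over $[\frac12,1]$ is at least $c\kappa|\log\delta|$. Translate this ray to $\ell$ and apply Jensen's inequality, noting that $dt=dv/2$. ∎

Next we send a much thinner signal along the same ray.

**Lemma 9.** *There is an absolute constant $C_*$ with the following property. Let $\phi$ be a smooth solution of (2) on $[0,1]\times\mathbb R^5$, let $I=\int_0^1e^hdt$, and suppose $\kappa I>C_*$. Then, for all sufficiently small $\delta$, the data $\phi[0]+(0,\kappa F(U)\zeta(Y))$ have no smooth solution on $[0,1]\times\mathbb R^5$.*

*Proof.* Suppose that $\phi+\psi$ is such a solution. Then $\psi=0$ for $u\le0$, and
$$\Box\psi-2\partial\phi\cdot\partial\psi=|\partial\psi|^2,$$
where the dot is the Euclidean product. Take $v_0=3$ in $\Psi$. All integrands below are supported in
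$$\mathcal D=\{0\le t\le1,\ U\ge0,\ \Theta\ge0\}.$$
On this set $1\le s\le4$, $U\le1$ and $|Y|\le2$. In particular, its time slices have measure at most $C\delta^3$. Define
$$\theta(t)=\Big(I^{-1}\int_t^1e^h\,dt'\Big)^4,\qquad a=\theta e^{-h},\qquad\Xi=a\Psi.$$
Since $\psi=0$ at $t=0$ and $\Xi=\partial_t\Xi=0$ at $t=1$, integration by parts gives
$$\iint|\partial\psi|^2\Xi+\int_{t=0}\partial_t\psi\,\Psi=\iint\psi\,Z,\qquad Z=\Box\Xi+2\operatorname{div}_{t,\mathbf x}(\Xi\,\partial\phi).\tag{5}$$
The second term on the left is at least $c\kappa\delta^3$.

Let $C_\phi$ denote constants that may depend on $\phi$. We have $|a|+|a'|+|a''|\le C_\phi\theta^{1/2}$. On $\mathcal D$,
$$|\partial_u\Psi|\le3\delta^{-1}\Theta^2,\qquad|\Psi|+|\partial_v\Psi|+|\nabla_y\Psi|\le C\delta^{-1/2}\Theta^2.$$
Using $\Box\Psi=0$, we find that
$$Z=(2a'+4a\,\partial_u\phi)\,\partial_u\Psi+O(C_\phi\delta^{-1/2}\theta^{1/2}\Theta^2).$$
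By (4), $|4\partial_u\phi-2h'|\le C_\phi\delta^{1/2}$ on $\mathcal D$. The factor $e^{-h}$ thus cancels the leading contribution of the background, leaving
$$|Z|\le b(t)\,\delta^{-1}\Theta^2,\qquad b=6|\theta'|e^{-h}+C_\phi\delta^{1/2}\theta^{1/2}.$$

For small $\delta$, we have $\partial_x\Theta\ge(2\delta)^{-1}$ on $\mathcal D$, so $\delta^{-1}\Theta^2\le\partial_x(\Theta^3)$. Integration by parts in $x$ and Young's inequality give
$$\iint|\psi Z|\le\iint b\,|\partial_x\psi|\,\Theta_+^3\le\iint|\partial\psi|^2\Xi+C\delta^3\int_0^1\frac{b^2e^h}{\theta}\,dt.$$
Finally, $(\theta')^2/\theta\le16I^{-2}e^{2h}$, so the last integral is at most $C/I+C_\phi\delta$. Substitution in (5) yields $\kappa\le C/I+C_\phi\delta$. If $C_*$ is large, this is false for all small $\delta$. ∎

*Proof of Theorem 2.* Use Lemma 8 with $\kappa=|\log\delta|^{-3/4}$. The norms of these data tend to zero with $\delta$, so we are done if the data have no smooth solution on $[0,1]$. Otherwise, $I\ge\frac14\exp(c|\log\delta|^{1/4})$. Apply Lemma 9 with amplitude $2C_*/I$ and a new, sufficiently small thickness. By Lemma 7, the added data have $X$ norm at most $C/I$, which also tends to zero. The resulting data are of the form $(0,g)$, with $g\ge0$ supported in the unit ball. ∎

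## 6. Linear Estimates

From now on $n=3$. Fix $k\ge2$ and $M\ge1$. Let $\|\cdot\|_k$ be the $H^k$ norm in the variables $(U,Y)$ over the slab $|U|\le M$, at a fixed time. This space is an algebra and embeds in $C^{k-2}$. Set
$$\bar dw=\sqrt\delta\,Lw\,dt+\nabla_Yw\cdot dy,\qquad D_w=\|\bar dw\|_k,$$
$$E_w=\|w\|_k+\|\partial_Uw\|_k+\sqrt\delta\,D_w.$$
The following estimate uses a weight in $u$, as in [1, 2].

**Lemma 10.** *Let $w$ be smooth and compactly supported on $[0,t_1]\times\mathbb R^3$, with $t_1\le1$. Suppose that $w[0]=0$, that $w=0$ for $U\le-M$, and that*
$$\|\Box_\delta w\|_k\le C_0(E_w+D_w+\varepsilon).$$
*Then $\sup E_w^2+\int_0^{t_1}D_w^2\,dt\le C\varepsilon^2$, where $C$ depends only on $k$, $M$ and $C_0$.*

*Proof.* With $w_U=\partial_Uw$, a computation gives
$$(\Box_\delta w)(w_U+\delta Lw)=L\Big(w_U^2+\delta w_ULw+\frac\delta2|\bar dw|^2\Big)+\frac12\partial_U|\bar dw|^2-\operatorname{div}_Y\big((w_U+\delta Lw)\nabla_Yw\big).$$
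The expression under $L$ is comparable to $w_U^2+\delta|\bar dw|^2$. Multiply by $e^{-U}$ and integrate over the slab. The boundary term at $U=M$ has a favorable sign, and the weight produces the integral of $\frac12e^{-U}|\bar dw|^2$. Apply this to all derivatives of $w$ in $(U,Y)$ of order at most $k$, and recover $w$ from $w_U$ by integration from $U=-M$. We get
$$E_w(t)^2+\int_0^tD_w^2\le C\int_0^tE_w(E_w+D_w+\varepsilon).$$
Absorb the term containing $D_w$ and use Gronwall's inequality. ∎

## 7. Transformation

We now describe how a background acts on a thin plane wave. The argument is a quantitative version, along one ray, of the exponential change of unknown in [2]. Write
$$|\phi|_{k,S}=\sup_S\sum_{j\le k}|\nabla^j\partial\phi|.$$

**Lemma 11.** *Let $k\ge2$, and let $\phi$ be smooth on $[0,1]\times\mathbb R^3$. Suppose that $|\phi|_{k,S_\delta(5)}\le R$, where $1\le R\le\delta^{-1/2}$. Set*
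$$h(t)=\frac12\int_0^t(\partial_{y_1}\phi)(t',t',0)\,dt'.\tag{6}$$
*Let $\psi$ solve $\Box\psi=Q(\phi,\psi)$, with $\psi=F(U)\zeta(Y)$ and $L\psi=h'(0)\psi$ at $t=0$. Then, on $S_\delta(2)$,*
$$\psi=e^{h(t)}\big(F(U)+w\big),\qquad\sum_{|\alpha|\le k-2}\big(|\partial_{U,Y}^\alpha w|+\delta|\partial_{U,Y}^\alpha Lw|\big)\le C_k\sqrt\delta R.$$

*Proof.* A function $e^h\gamma$ solves the equation exactly when $\Box_\delta\gamma=\mathcal R\gamma$, where
$$\mathcal R\gamma=\sqrt\delta\,(\partial_x\phi)\,\partial_{Y_1}\gamma+(\partial_{y_1}\phi-2h')\,\partial_U\gamma-2\delta h'L\gamma-\delta(h''+h'^2)\gamma.$$
The coefficient $\partial_{y_1}\phi-2h'$ vanishes on $\ell$. On $S_\delta(5)$, it is therefore $O(\sqrt\delta R)$, as are its $(U,Y)$ derivatives of order at most $k$. We also have $|h'|+|h''|\le CR$.

Define $w$ by solving the linear problem
$$\Box_\delta w=\zeta(Y)\,\mathcal R(F+w),\qquad w[0]=0.$$
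This function is smooth, compactly supported, and zero for $U\le0$. With $M=2$, the bounds on the coefficients give
$$\|\Box_\delta w\|_k\le C\sqrt\delta R\,(E_w+D_w+1).$$
Lemma 10 and Sobolev embedding give the asserted bound for $w$.

Let $p\in S_\delta(2)$. By Lemma 6, $\zeta=1$ on $J(p)\cap\{u\ge0\}$. Since $\Box_\delta F=0$, the functions $e^h(F+w)$ and $\psi$ solve the same equation on $J(p)$ with the same data. Hence they agree at $p$. ∎

## 8. Blow Up under the Null Condition

We begin with a free wave for which (6) is much larger than the critical norm.

**Lemma 12.** *Let $N$ be large and $\lambda=2^N$. There is a smooth solution $\varphi$ of $\Box\varphi=0$, even in $y_2$, such that*
$$\|\varphi[0]\|_{\mathcal H^j}+\|\varphi|_{v=0}\|_{H^j}\le C\lambda^{j-3/2}\sqrt N\quad(j=1,2,3),\qquad|\partial^\alpha\varphi|\le C_\alpha\lambda^{|\alpha|}\sqrt N.$$
*The associated function (6) satisfies $0\le h\le CN$ and $\int_0^1h\,dt\ge cN$.*

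*Proof.* Let
$$\mathcal E=\{(\tau,\eta)\in\mathbb R\times\mathbb R^2:\ \lambda\le\tau\le2\lambda,\ 2\sqrt\tau\le|\eta|\le\tau\},\qquad\Omega=\frac{|\eta|^2}{2\tau}.$$
Note that $\Omega\ge2$ on $\mathcal E$. With $a=\lambda^{-3}\eta_1/\Omega$, define
$$\varphi=\int_{\mathcal E}a\cos\big(\eta\cdot y-\tau u-\tfrac12\Omega v\big)\,d\tau\,d\eta.\tag{7}$$
Each cosine is a free wave. Polar coordinates in $\eta$ give
$$K:=\int_{\mathcal E}\frac{a\eta_1}{\Omega}=\lambda^3\int_{\mathcal E}a^2=4\pi\lambda^{-3}\int_\lambda^{2\lambda}\tau^2\log\frac{\sqrt\tau}{2}\,d\tau\approx N.$$
The spatial frequency $(\tau-\Omega/2,\eta)$ has size comparable to $\lambda$. As a function of $(\tau,\eta)$, it is injective with Jacobian between $1$ and $5/4$. The Sobolev bounds follow from Plancherel's theorem. The pointwise bounds follow from Cauchy–Schwarz, since $|\mathcal E|\le C\lambda^3$.

On $\ell$, the phase in (7) is $-\Omega t$. Thus
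$$h(t)=\frac12\int_{\mathcal E}\frac{a\eta_1}{\Omega}(1-\cos\Omega t)\,d\tau\,d\eta.$$
As $a\eta_1\ge0$ and $\Omega\ge2$, we have $0\le h\le K$ and $\int_0^1h\ge K/4$. ∎

*Proof of Theorem 3.* Put $\rho=\frac12(\frac12-\beta)>0$. We construct the three components in turn and let $N\to\infty$.

**The first component.** Let $\phi_1$ be the free wave with data $N^{\rho-1}\chi\varphi[0]$, where $\chi$ is a fixed cutoff equal to $1$ for $|\mathbf x|\le3$ and supported in $|\mathbf x|<4$. Lemmas 7 and 12 give
$$\|\phi_1[0]\|_{X^\beta}\le CN^{\rho-1/2+\beta}=CN^{-\rho}.$$
For $0\le t\le1$ and $|\mathbf x|\le2$, we have $\phi_1=N^{\rho-1}\varphi$. The function $h$ associated with $\phi_1$ therefore satisfies
$$0\le h\le CN^\rho,\qquad\int_0^1e^h\,dt\ge e^{cN^\rho},\tag{8}$$
where the second bound uses Jensen's inequality.

**The second component.** Apply Lemma 11 to $\phi_1$ with $k=5$, $R=\lambda^7$ and $\delta=\lambda^{-16}$. Let $\phi_2=N^{-1}\sqrt\delta\,\psi$. By Lemma 7,
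$$\|\phi_2[0]\|_{X^\beta}\le CN^{\beta-1}.$$
On $S_\delta(2)$, we have
$$\phi_2=N^{-1}\sqrt\delta\,e^h\big(F(U)+w\big),$$
where $w$ and its first derivatives in $(U,Y)$ are $O(\lambda^{-1})$. Each derivative in $(t,\mathbf x)$ costs at most $C\delta^{-1}$. Since $\rho<1$, (8) gives, for large $N$,
$$|\phi_2|_{2,S_\delta(2)}\le CN^{-1}\sqrt\delta\,e^{CN^\rho}\delta^{-3}\le\delta^{-3}.\tag{9}$$

**The third component.** Let $\vartheta=\sqrt\delta$, and consider the null segment
$$\ell'(t)=\big(t,\ -\delta/4+t\cos\vartheta,\ t\sin\vartheta,\ 0\big),\qquad0\le t\le1.$$
Along it, $\frac14\le U\le\frac34$ and $|Y|\le1$. Translate, and rotate the $(x,y_1)$ plane, to obtain primed coordinates in which $\ell'$ is the standard segment. These operations preserve $Q$. We have
$$\partial_{y_1'}=\delta^{-1}\sin\vartheta\,\partial_U+\delta^{-1/2}\cos\vartheta\,\partial_{Y_1}.$$
Since $F'=1$ along $\ell'$, it follows that $\partial_{y_1'}\phi_2\ge e^h/(2N)$ there. Let $H$ be the function (6) for $\phi_2$ in the primed coordinates. By (8),
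$$H(1)\ge\frac{e^{cN^\rho}}{4N}.\tag{10}$$

Set $\delta'=\delta^8$. The primed box $S'_{\delta'}(5)$ lies within spatial distance $10\delta^4$ of $\ell'$, so it is contained in $S_\delta(2)$. By (9), Lemma 11 applies to $\phi_2$ with $k=2$, $R=\delta^{-3}$ and thickness $\delta'$. It gives a smooth solution of $\Box\psi'=Q(\phi_2,\psi')$ with
$$\psi'(p)\ge\tfrac12e^{H(1)}$$
at the point $p$ where $t=1$, $U'=1$ and $Y'=0$.

The data $\psi'[0]$ are supported in the unit ball, and each of their $C^j$ norms is bounded by a power of $\lambda=2^N$. By (10), $e^{H(1)}$ grows faster than every such power. Therefore
$$\Phi=1-\psi'/\psi'(p)$$
solves $\Box\Phi=Q(\phi_2,\Phi)$ and vanishes at $p$, while $\Phi[0]-(1,0)\to0$ in $C_c^\infty$.

Let $T_*\in(0,1]$ be the first time at which $\Phi$ has a zero. For $t<T_*$, the function $\phi_3=-\log\Phi$ solves the third equation in (3). Its data tend to zero in $C_c^\infty$, and its supremum tends to infinity as $t\uparrow T_*$. ∎

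*Proof of Corollary 4.* Rescale and translate the preceding construction to obtain data of norm at most $2^{-j}\epsilon$, supported in the disjoint open balls $\mathcal O_j$ of center $(4^{-j},0,0)$ and radius $4^{-j-1}$. The corresponding function $\Phi^{(j)}$ vanishes at a point $p_j$ whose time coordinate tends to zero. The base of $J(p_j)$ is a compact subset of $\mathcal O_j$. Take the sum of these data.

Suppose that a solution in the stated class exists, and take $j$ large. Uniqueness for energy class solutions of linear wave equations with smooth coefficients shows that $\phi_1$, and then $\phi_2$, agree near $J(p_j)$ with the $j$th smooth solution.

The right side of the equation for $\phi_3$ is locally integrable, and $\phi_3\in H^1\cap L^\infty$. By mollification, we may test this equation against $e^{-\phi_3}$ times any test function. This gives
$$\Box e^{-\phi_3}=Q(\phi_2,e^{-\phi_3}).$$
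The function $e^{-\phi_3}-1$ is in the energy class, so linear uniqueness gives $e^{-\phi_3}=\Phi^{(j)}$ almost everywhere in $J(p_j)$. Since $\Phi^{(j)}(p_j)=0$, this contradicts the boundedness of $\phi_3$. ∎

## 9. Instability

In this section we assume the hypothesis of Theorem 5, with $T=1$. Fix $e,\omega,\nu$, and rotate so that $Bw=\mathcal N(e\,dy_1,w\,du)$. For a smooth solution $\phi$, high frequency perturbations are governed by
$$LW=\mathcal N(d\phi,W\,du).\tag{11}$$
Let $\mathcal M(t)$ be the fundamental matrix of (11) along $\ell$.

**Lemma 13.** *Given $h_0\ne0$ and $0<\epsilon'<\epsilon$, there are $t_0\in(0,1]$ and a smooth solution $\phi$ with compactly supported data such that*
$$\|\phi[0]\|_X<\epsilon',\qquad|\mathcal M(t_0)-e^{2h_0B}|<\epsilon'.$$

*Proof.* For $G(U,Y)=\int\widehat G\,e^{i(\tau U+\eta\cdot Y)}d\tau\,d\eta$, define
$$h_G(t)=\frac12\int_0^t\!\!\int i\eta_1\,e^{it'|\eta|^2/(2\tau)}\,\widehat G\,d\tau\,d\eta\,dt'.$$
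This is a continuous linear functional of $G\in H^3$. If $G$ is the trace on $v=0$ of the wave (7), regarded as a function of $(u,y)$, then $h_G$ is the function $h$ of Lemma 12. Choose $t_0$ with $h(t_0)\ge cN$. By density and multiplication by a constant, there is a real $G\in C_c^\infty$, even in $Y_2$, with
$$h_G(t_0)=h_0,\qquad\|G\|_{H^j}\le C|h_0|N^{-1/2}\lambda^{j-3/2}\quad(j=1,2).$$
Take
$$\phi[0]=\sqrt\delta\,e\,(G,\delta^{-1}\partial_UG).$$
Lemma 7, with $\mu=\lambda/\delta$,  bounds its $X$ norm by $C|e||h_0|N^{-1/2}$ for every $\delta$. Fix $N$ so that this is less than $\epsilon'$. We now keep $G$ fixed and let $\delta\to0$. We use the norms of Section 6, with $k=2$ and $\operatorname{supp}G\subset\{|U|<M\}$.

Let $f$ solve $\Box_\delta f=0$, with $f=G$ and $Lf=0$ at $t=0$. Then $\widehat f=m_\delta\widehat G$, where
$$m_\delta=\frac{\omega_-e^{i\omega_+t}-\omega_+e^{i\omega_-t}}{\omega_--\omega_+},\qquad\omega_\pm=\frac{-\tau\pm\sqrt{\tau^2+\delta|\eta|^2}}{\delta}.$$
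The roots have opposite signs, so $|m_\delta|\le1$ and $|\tau\partial_tm_\delta|\le|\eta|^2$. Moreover, $m_\delta\to e^{it|\eta|^2/(2\tau)}$ for $\tau\ne0$. Thus $f$ and $\partial_ULf$ are bounded in every Sobolev space in $(U,Y)$. Integrating from $U=-M$ bounds $Lf$ on the slab, and we conclude that
$$E_f+D_f+\|Lf\|_2\le C,\qquad\int_0^{t_0}\partial_{Y_1}f\big|_\ell\,dt\to2h_0.\tag{12}$$

Write $\phi=\sqrt\delta\,(ef+z)$, so that $z[0]=0$. For any function $g$,
$$\sqrt\delta\,dg=\delta^{-1/2}\partial_Ug\,du+\bar dg.$$
By the null condition, the bilinear expression $\mathcal A(g,g')=\delta^{3/2}\mathcal N(dg,dg')$ equals
$$\mathcal N(\partial_Ug\,du,\bar dg')+\mathcal N(\bar dg,\partial_Ug'\,du)+\sqrt\delta\,\mathcal N(\bar dg,\bar dg').$$
Hence $\|\mathcal A(g,g')\|_2\le C(E_gD_{g'}+D_gE_{g'})$. Antisymmetric forms vanish on the pair $(df,df)$, so $\mathcal A(ef,ef)$ is a constant vector times
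$$\delta^{3/2}Q_0(f,f)=\sqrt\delta\,\big(2\,\partial_Uf\,Lf+\delta(Lf)^2-|\nabla_Yf|^2\big).$$
By (12), this has norm $O(\sqrt\delta)$. The equation for $z$ is
$$\Box_\delta z=\mathcal A(ef,ef)+2\mathcal A(ef,z)+\mathcal A(z,z).$$
As long as $E_z\le1$, its right side has norm at most $C(E_z+D_z+\sqrt\delta)$. Lemma 10 and a continuity argument give $\sup E_z^2+\int_0^1D_z^2\le C\delta$.

The $du$ component of $d\phi$ does not contribute to (11). Also, $\partial_{Y_2}f=0$ on $\ell$, by evenness. The coefficient matrix of (11) along $\ell$ is therefore $(\partial_{Y_1}f)B$, up to an error of size $O(\sqrt\delta)$ in $L^1_t$. By (12) and Gronwall's inequality, $\mathcal M(t_0)\to e^{2h_0B}$. ∎

*Proof of Theorem 5.* We use a standard stability argument from nonlinear geometric optics; compare [4]. Let $\phi$ be a smooth solution with compactly supported data of norm less than $\epsilon/2$. Solve (11) with $W(0)=W_0\in C_c^\infty$. For $\Lambda=2^k$, set
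$$w=\Lambda^{-3/2}W\cos\Lambda u.$$
Lemma 7 gives $\|w[0]\|_X\le C\|W_0\|_{L^2}+o(1)$ as $\Lambda\to\infty$, with $C$ absolute. We take $\|W_0\|_{L^2}=c\epsilon$, so that this norm is less than $\epsilon/2$.

Let $\phi^\Lambda=\phi+w+z$ be the solution with $z[0]=0$. Then
$$\Box z=2\mathcal N(d\phi+dw,dz)+\mathcal N(dz,dz)+r,$$
$$r=2\mathcal N(d\phi,dw)+\mathcal N(dw,dw)-\Box w.$$
Let $\|g\|_*$ be the sum of the $L^2$ norms of the derivatives of $g$ of order at most $2$ with respect to $\Lambda^{-1}\partial_x$ and $\nabla_y$. Rescaling the algebra property of $H^2$ gives
$$\|gg'\|_*\le C\Lambda^{1/2}\|g\|_*\|g'\|_*.$$
Equation (11) cancels the terms of order $\Lambda^{-1/2}$ in $r$, and the null condition cancels the leading term of $\mathcal N(dw,dw)$. Thus $\|r\|_*\le C\Lambda^{-3/2}$. The rescaled derivatives of $d\phi+dw$ are bounded, so the energy inequality gives
$$\|dz(t)\|_*\le C\int_0^t\big(\|dz\|_*+\Lambda^{1/2}\|dz\|_*^2+\Lambda^{-3/2}\big)\,dt'.$$
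For large $\Lambda$, it follows that $\|dz\|_*\le C\Lambda^{-3/2}$. Since $\phi$ and $W$ are fixed smooth functions,
$$\Lambda^{3/2}P_k\phi^\Lambda(t)=W(t)\cos\Lambda u+o(1)\quad\text{in }L^2.\tag{13}$$

Take $W_0$ to be a scalar function times a unit vector $w_0$. Shrink its support to the origin while keeping its $L^2$ norm equal to $c\epsilon$. By continuous dependence for (11),
$$\|W(t_0)\|_{L^2}\to c\epsilon\,|\mathcal M(t_0)w_0|.$$
Under Condition 2, the group $\{e^{2h_0B}:h_0\in\mathbb R\}$ is unbounded for some $B$. Lemma 13 and (13) then make $\|\phi^\Lambda(t_0)\|_{B^{3/2}_{2,1}}$ arbitrarily large. This proves the second assertion.

Under Condition 1, fix $B$, $h_0$ and $w_0$ with $c_0=|(e^{2h_0B}-\mathrm{Id})w_0|>0$. Perform the construction twice with the same $W_0$, once on the background from Lemma 13 and once on the zero background. The two sets of data differ by at most $\epsilon'+o(1)$ in $X$, because $w[0]$ depends on the background only through the term $\Lambda^{-3/2}\partial_tW\cos\Lambda u$.

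As the support of $W_0$ shrinks, the $L^2$ distance between the two amplitudes at time $t_0$ tends to $c\epsilon|(\mathcal M(t_0)-\mathrm{Id})w_0|$. By (13), the solutions differ by at least $cc_0\epsilon/4$ in $B^{3/2}_{2,1}$ once $\epsilon'$ is small and $\Lambda$ is large. Since $\epsilon'$ is arbitrary, the first assertion follows. ∎

## 10. Related Directions

We do not know whether the restriction $\beta<\frac12$ in Theorem 3 is optimal. It matches the ratio $\sqrt N$ between the amplification and the norm in Lemma 12, but we have not proved well-posedness on the other side of this threshold.

When Condition 1 holds and Condition 2 fails, Theorem 5 rules out a uniformly continuous flow but does not rule out a priori bounds. A well-posedness theory for such systems would have to incorporate the rotation $e^{2hB}$, perhaps through a renormalization like Tao's for wave maps [17].

Finally, the balance between amplification and norm used here occurs for null forms only when $n=3$. Our construction gives no obstruction to the division problem under the null condition when $n=4$ or $5$. Related estimates and model problems are surveyed in [11, 13].

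## References

[1] S. Alinhac, *The null condition for quasilinear wave equations in two space dimensions I*, Invent. Math. 145 (2001).

[2] J. Anderson and S. Zbarsky, *Stability and instability of traveling wave solutions to nonlinear wave equations*, arXiv preprint (2020).

[3] T. Candy and S. Herr, *On the division problem for the wave maps equation*, Ann. PDE 4 (2018).

[4] O. Guès, *Développement asymptotique de solutions exactes de systèmes hyperboliques quasilinéaires*, Asymptotic Anal. 6 (1993).

[5] S. Klainerman and M. Machedon, *Space-time estimates for null forms and the local existence theorem*, Comm. Pure Appl. Math. 46 (1993).

[6] S. Klainerman and M. Machedon, *Smoothing estimates for null forms and applications*, Duke Math. J. 81 (1995).

[7] S. Klainerman and M. Machedon, *Estimates for null forms and the spaces $H_{s,\delta}$*, Int. Math. Res. Not. (1996).

[8] H. Lindblad, *A sharp counterexample to the local existence of low-regularity solutions to nonlinear wave equations*, Duke Math. J. 72 (1993).

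[9] H. Lindblad, *Counterexamples to local existence for semi-linear wave equations*, Amer. J. Math. 118 (1996).

[10] M. Liu and C. Wang, *Concerning ill-posedness for semilinear wave equations*, Calc. Var. Partial Differential Equations 60 (2021).

[11] S. Klainerman and S. Selberg, *Bilinear estimates and applications to nonlinear wave equations*, Commun. Contemp. Math. 4 (2002).

[12] E. Mitidieri and S. I. Pohozaev, *A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities*, Proc. Steklov Inst. Math. 234 (2001).

[13] D. Tataru, *Nonlinear wave equations*, Proceedings of the ICM (2002), arXiv:math/0304397.

[14] J. Sterbenz, *Global regularity for general non-linear wave equations I. (6+1) and higher dimensions*, Comm. Partial Differential Equations 29 (2004).

[15] J. Sterbenz, *Global regularity and scattering for general non-linear wave equations II. (4+1) dimensional Yang–Mills equations in the Lorentz gauge*, Amer. J. Math. 129 (2007).

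[16] T. Tao, *Ill-posedness for one-dimensional wave maps at the critical regularity*, Amer. J. Math. 122 (2000).

[17] T. Tao, *Global regularity of wave maps II. Small energy in two dimensions*, Comm. Math. Phys. 224 (2001).

[18] D. Tataru, *Local and global results for wave maps I*, Comm. Partial Differential Equations 23 (1998).

[19] D. Tataru, *On the equation $\Box u=|\nabla u|^2$ in $5+1$ dimensions*, Math. Res. Lett. 6 (1999).

[20] D. Tataru, *On global existence and scattering for the wave maps equation*, Amer. J. Math. 123 (2001).

[21] Z. Zhang and Y. Zhou, *Non-time-decaying global classical solutions to nonlinear wave equations in 3D under the null condition*, arXiv:2608.29500.

[22] Y. Zhou, *Local existence with minimal regularity for nonlinear wave equations*, Amer. J. Math. 119 (1997).
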